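\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\base}{\mathrm{base}}

\begin{document}

\title{Extremal surfaces and undecidability in a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the use of $3$--manifolds and linear programming to find
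extremal surfaces in free groups, we ask whether such surfaces can be
detected in hyperbolic groups. We build a single $C'(1/6)$ group in which no
algorithm decides whether an element bounds an extremal surface, or whether
its stable commutator length is less than a given rational number.
\end{abstract}

\maketitle

\section{Definitions and introduction}

Suppose that $G$ is the fundamental group of a connected complex, and that
$g\in G$ has infinite order.

\begin{definition}
A compact oriented surface $S$, mapped into the complex, is
\emph{admissible} for $g$ if it has no closed components and each component
of $\partial S$ represents a positive power of $g$. The sum of these powers is
the \emph{degree} of $S$. The \emph{stable commutator length} of $g$ is
\[ \scl(g)=\inf_S\frac{-\chi(S)}{2\deg S}, \]
where $S$ ranges over admissible surfaces. We call $S$ \emph{extremal} if it
attains the infimum.
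\end{definition}

\begin{remark}
For $g\in[G,G]$ this number equals $\inf_n \cl(g^n)/n$, where $\cl$ is
commutator length \cite[Section 2.1]{scl}. An extremal surface forces
$\scl(g)$ to be rational. It is also $\pi_1$--injective
\cite[Proposition 2.104]{scl}. This is the source of the closed surface
subgroups which Calegari \cite{hom} and Gordon--Wilton \cite{GW} find in
doubles of free groups by homological methods.
\end{remark}

\begin{remark}
Suppose a null-homologous word in a free group lifts, in a finite cover of a
handlebody, to disjoint simple curves on the boundary. Then $3$--manifold
topology shows that its $\scl$ is rational, with denominator controlled by
the degree of the cover (see \cite[Section 1]{Ma}). Gordon and Wilton asked
whether there is always such a cover, and Manning \cite{Ma} showed that there
is not.

The conclusion holds all the same. Calegari \cite{rat} finds an extremal
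surface for each nontrivial element of the commutator subgroup by solving a
finite linear program, which computes $\scl$ and bounds its denominator.
Linear programs also compute the Gromov norm in doubles of free groups
\cite{CW}, and $\scl$ in many graphs of groups \cite{Ch}. In
Baumslag--Solitar groups extremal surfaces need not exist, but Chen \cite{Ch}
gives an algorithmic criterion for their existence.
\end{remark}

One would like some part of this picture to carry over to hyperbolic groups.

\begin{question}\label{q:main}
Let $G$ be a hyperbolic group, and let $g$ range over $[G,G]$.
\begin{enumerate}
\item Can one decide whether $g$ has an extremal surface?
\item Can one decide whether $\scl(g)$ is less than a given rational number?
\item When $\scl(g)$ is rational, is its denominator bounded by a recursive
function of the length of $g$?
\end{enumerate}
\end{question}

We show in Section \ref{s:examples} that all three answers are no, and that
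one group serves for all three (Corollaries \ref{c:undec} and \ref{c:denom}).
In this group we attach to each recursively enumerable set $W$ an element $g$
and a rational number. The rational number equals $\scl(g)$ exactly when $W$
is empty, and $g$ has an extremal surface exactly when $W$ is finite (Theorem
\ref{t:main}). By contrast, commutator length itself is computable in
torsion-free hyperbolic groups, since one can decide whether equations have
solutions there \cite{RS}.

\begin{remark}
Irrational values of $\scl$ occur in finitely presented groups
\cite{Zh,FL}, and Heuer \cite{He} realizes every non-negative right-computable
number in a recursively presented group. Those groups are not hyperbolic. In
hyperbolic groups $\scl$ is conjectured in \cite[Problem 18.40]{KN} to be
rational. When $W$ is infinite our elements violate this, but our concern here
is with the decision problems. We do not address whether $\scl$ can be
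approximated, or whether doubles contain surface subgroups which are not
extremal.
\end{remark}

\begin{remark}
Here is an outline. Our group is a graph of free groups in which certain long
positive words bound towers of annuli. The letter frequencies at the foot of
a tower record the score of one play of a game. An admissible surface for $g$
has a fixed supply of letters to use up. Towers cost nothing, and one
particular letter can be capped off cheaply, so the best surface of this kind
encodes the best play. A quasimorphism shows that no other surface does
better.

Several ingredients are borrowed. Tiles which do arithmetic with carries come
from Kari \cite{Ka}. The counting quasimorphisms are those of Brooks
\cite{Br} and Epstein--Fujiwara \cite{EF}, and we parse words in the manner of
Dumont--Thomas \cite{DT}. Cutting along a free factor follows \cite{sails},
and minimizing $\scl$ over all loops with given letter counts appears in
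\cite{CW}. Encoding Hilbert's tenth problem in products of integer matrices
is classical \cite{SS}.
\end{remark}

\section{Games and tiles}\label{s:tiles}

A word is \emph{positive} if it contains no inverse letters. A path in a
directed graph is \emph{directed} if it crosses each of its edges forwards.

\begin{definition}
A \emph{game} consists of a finite set $I$ of \emph{moves}, a starting point
$\xi_0\in\Z^k$, and, for each $i\in I$, an affine map $T_i\colon\Z^k\to\Z^k$
and a \emph{payoff} $p_i\colon \Z^k\to\Z^2$. The two coordinates of $p_i$ are
polynomials with integer coefficients. A \emph{play} is a finite word
$\sigma=i_1\cdots i_n$ in $I$, possibly empty. Its \emph{value} at discount
$\theta$ is
\[ V(\sigma)=(V_1(\sigma),V_2(\sigma))=
\sum_{j=1}^n\theta^j\,p_{i_j}\bigl(T_{i_{j-1}}\circ\cdots\circ
T_{i_1}(\xi_0)\bigr). \]
\end{definition}

Fix a game. The pairs of integer polynomials of degree at most
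$\max_i\deg p_i$ form a lattice $\Z^d$, which we give the supremum norm.
Define linear maps $N_i\colon\Z^d\to\Z^d$ and
$\eta=(\eta_1,\eta_2)\colon\Z^d\to\Z^2$ by $N_ip=p\circ T_i$ and
$\eta(p)=p(\xi_0)$. For a play $\sigma=i_1\cdots i_n$, put
$N_\sigma=N_{i_1}\cdots N_{i_n}$. Then
\begin{equation}\label{e:value}
V(\sigma i)=V(\sigma)+\theta^{n+1}\eta(N_\sigma p_i).
\end{equation}
Choose an integer $m\geq2$ with $\|N_i\|\leq m/2$ for all $i$. Let $K\geq 200$
be a large multiple of $6$, and set
\[ \theta=\frac1{mK},\qquad \ell=\lfloor K/100\rfloor,\qquad R=10K. \]
The last term of \eqref{e:value} is at most $\theta(2K)^{-n}$ times a constant
independent of $K$. So $V$ extends continuously to infinite plays, and for
large $K$ we have $|V_1|,|V_2|<1$ on all plays.

Let $A$ be the alphabet with letters $a_0,a_0'$ and $a_j^+,a_j^-$ for
$1\leq j\leq d$. Define an additive map $v$ from words in $A$ to $\Z^d$ by
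sending $a_0,a_0'$ to $0$ and $a_j^\pm$ to $\pm$ the $j$th basis vector. A
\emph{tile of weight $u\in\Z^d$} is a positive word of length $K$ made up of
\begin{itemize}
\item $|u_j|$ copies of $a_j^+$ or $a_j^-$, according to the sign of $u_j$,
for each $j$;
\item $K/2$ copies of $a_0$; and
\item copies of $a_0'$.
\end{itemize}
Thus $v$ takes the value $u$ on such a tile.

Let $F$ be free on $A\cup\{x,y,z,b\}$. We define a finite directed graph
$\Lambda$, each edge of which carries an \emph{input} and a \emph{tile}. It is
the disjoint union of the following graphs.
\begin{enumerate}
\item For each move $i$, a graph $\Lambda_i$ with vertex set
$\{0,\ldots,m-1\}^d$. Given a vertex $c$ and a letter $a\in A$, write
\[ c+N_iv(a)+p_i=mu+c', \]
with $c'$ a vertex and $u\in\Z^d$. There is an edge from $c$ to $c'$ with
input $a$ and a tile of weight $u$.
\item A rose $\Lambda_\base$ with one edge of input $a$ for each $a\in A$. Its
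tile is a positive word in which $x$, $y$, $z$ occur respectively
\[ K/3+\eta_1(v(a)),\qquad K/3,\qquad K/3+\eta_2(v(a)) \]
times, and no other letter occurs.
\item Two loops $\Lambda_+$ and $\Lambda_-$, with inputs $b$ and $b^{-1}$, each
with a tile of weight $0$.
\end{enumerate}
The graph and the weights do not depend on $K$. The inputs make
$\Lambda_\base$ and each $\Lambda_i$ into finite covers of the rose on $A$.

\begin{lemma}\label{l:random}
If $K$ is large, every tile has length between $K/2$ and $2K$, and the letters
of the tiles can be ordered so that no word of length $\ell$ appears in two
different places among the tiles.
\end{lemma}
\begin{proof}
For large $K$ the lengths are as claimed, and no letter makes up more than
$3/5$ of a tile. Order each tile independently and uniformly at random. Given
two places, reveal the letters in them from left to right, one tile after the
other. For the two words to agree, each letter of the later one must equal a
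letter already revealed. This has conditional probability at most $2/3$,
since at most $2\ell$ letters have been revealed. There are $O(K^2)$ pairs of
places, and $K^2(2/3)^\ell\to0$.
\end{proof}

We fix such a $K$ and such tiles. Reading inputs or tiles along an edge path
$\gamma$, with inverses on backward edges, gives elements $\inp(\gamma)$ and
$\out(\gamma)$ of $F$. We regard these as reduced words. If $\pi$ is a directed
path in $\Lambda_i$ from $c$ to $c'$, then
\begin{equation}\label{e:carry}
m\,v(\out(\pi))=N_i\,v(\inp(\pi))+|\pi|\,p_i+c-c'.
\end{equation}
For a nontrivial directed path $\pi$, let $\core(\pi)$ be $\out(\pi)$ with its
first $\ell$ and last $\ell$ letters deleted.

\begin{lemma}\label{l:recognize}
Let $\gamma$ be a reduced edge path in $\Lambda$.
\begin{enumerate}
\item In reducing the product of the tiles along $\gamma$, each tile loses
fewer than $\ell$ letters at each end. Each positive subword of
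$\out(\gamma)$ is a subword of $\out(\pi)$ for a directed subpath $\pi$ of
$\gamma$.
\item For any nontrivial directed path $\pi$, the occurrences of $\core(\pi)$
in $\out(\gamma)$ are exactly those coming from occurrences of $\pi$ in
$\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cancellation takes place only where $\gamma$ changes direction. The two edges
involved are distinct, so their tiles share no prefix or suffix of length
$\ell$. This gives (1), and shows that each occurrence of $\pi$ yields one of
$\core(\pi)$.

Conversely, the core of an edge $e$ has length at least $3\ell$. So an
occurrence of it in $\out(\gamma)$ has $\ell$ consecutive letters coming from a
single edge of $\gamma$. By Lemma \ref{l:random} that edge is $e$, crossed
forwards, and the occurrence is the core of that edge. In $\core(\pi)$ the
cores of consecutive edges are separated by $2\ell$ letters, which leaves no
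room for another edge of $\gamma$ between them.
\end{proof}

Now let $L\geq K$ be an integer, to be fixed in Section \ref{s:splice}. Let $Y$
be the rose for $F$, let $Y'$ be a rose on new letters $f_1,\ldots,f_4$, and put
\[ \omega=[f_1^L,f_2^L]\,[f_3^L,f_4^L]. \]
Form a complex $X$ from $Y\sqcup Y'$ by attaching $\Lambda\times[0,1]$ to $Y$
along $\inp$ and $\out$, and attaching an annulus along $z^L$ and $\omega$. All
the attaching maps are $\pi_1$--injective, by Lemma \ref{l:recognize} in the
case of $\out$. So $X$ is a graph of spaces, and its vertex and edge groups
embed in $\pi_1(X)$.

\begin{definition}\label{d:group}
The \emph{group of the game} is $G=\pi_1(X)*\langle r,s\rangle$, the
fundamental group of the wedge of $X$ with two circles.
\end{definition}

Thus $G$ is generated by the letters named so far, together with a letter
$t_c$ for each vertex $c$ of $\Lambda$. The relations are $z^L=\omega$ and
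\[ t_c\,\inp(e)\,t_{c'}^{-1}=\out(e)
\quad\mbox{for each edge $e$ from $c$ to $c'$.} \]

\begin{lemma}\label{l:small}
This presentation is $C'(1/6)$, and no relator is a proper power. In
particular $G$ is torsion-free and hyperbolic.
\end{lemma}
\begin{proof}
The relator $z^{-L}\omega$ has length $9L$, and by inspection its pieces are
powers of single letters, of length at most $L$. A piece it shares with an
edge relator is a power of $z$ inside a tile, so has length at most $\ell$.

The input letter of an edge relator is flanked by letters $t_c^{\pm1}$. So by
Lemma \ref{l:random}, a piece shared by edge relators cannot contain $\ell$
consecutive letters of a tile. Its length is at most $2\ell+1<K/12$, while the
relators are longer than $K/2$. Clearly none is a proper power. The last
assertion is standard \cite[Chapter V]{LS}.
\end{proof}

The next lemma builds the towers mentioned in the introduction.

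\begin{lemma}\label{l:tower}
For each play $\sigma$ there is an annulus in $X$ whose two oriented boundary
curves read positive words in $x,y,z$, with total letter counts proportional to
\[ \bigl(K/3+V_1(\sigma),\ K/3,\ K/3+V_2(\sigma)\bigr). \]
\end{lemma}
\begin{proof}
Let $J=(m^d)!$. If $w$ is a nonempty positive word in $A$, then $w^J$ is the
input of a closed directed path in $\Lambda_i$. The output $w'$ of this path is
conjugate to $w^J$ in $\pi_1(X)$, and \eqref{e:carry} gives
\[ \frac{v(w')}{|w'|}=\theta\Bigl(N_i\frac{v(w)}{|w|}+p_i\Bigr). \]
Write $\sigma=i_1\cdots i_n$. Start with the tile of $\Lambda_\pm$, which is
conjugate to $b^{\pm1}$, and apply this operation with $i=i_n,\ldots,i_1$ in
turn. By \eqref{e:value}, the resulting word $w_\pm$ satisfies
$\eta(v(w_\pm))=|w_\pm|\,V(\sigma)$. Now read $w_\pm$ as an input in
$\Lambda_\base$. The output has the stated proportions and is conjugate to
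$b^{\pm J^n}$. So the two outputs together bound an annulus.
\end{proof}

\section{Counting}\label{s:count}

For $\lambda\in[0,1]$, set
\[ M(\sigma)=V_2(\sigma)-\lambda V_1(\sigma),\qquad
M=\sup_\sigma M(\sigma). \]
The empty play shows that $M\geq0$. Let $\psi$ be the additive function on
words in $x,y,z$ given by
\[ \psi(x)=-\lambda,\qquad \psi(y)=-(1-\lambda)-3M/K,\qquad \psi(z)=1. \]
It is at most $1$ on each letter. It has been chosen to be non-positive on the
boundaries of the towers, and nearly zero, relative to length, on the best
ones. In this section we bound it above by a quasimorphism which does not
notice the annuli in $\Lambda\times[0,1]$.

\begin{definition}
Let $\D_0$ be the set of positive words of length $R$ in $A\cup\{x,y,z\}$, other
than $z^R$, which are not subwords of $\out(\pi)$ for any directed path $\pi$.
The set $\D$ of \emph{flaws} is the smallest set containing $\D_0$ with the
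following property: if $\pi$ is a directed path outside $\Lambda_\pm$ and
$\inp(\pi)\in\D$, then $\core(\pi)\in\D$. A word is \emph{flawless} if it has no
subword in $\D$.
\end{definition}

Flaws are positive words not containing $b$. By Lemma \ref{l:random}, no tile
contains $z^{\ell+1}$. Hence no flaw is a power of $z$, and no word
$\out(\gamma)$ contains $z^{2\ell+1}$. For a reduced word $w$, let $\nu(w)$ be
the largest number of pairwise disjoint occurrences of flaws in $w$.

\begin{lemma}\label{l:invariant}
For every reduced path $\gamma$ in $\Lambda$,
$\nu(\inp(\gamma))=\nu(\out(\gamma))$.
\end{lemma}
\begin{proof}
The word read from the inputs of $\gamma$ is already reduced. An occurrence of
a flaw in it is the input of a directed subpath $\pi$ outside $\Lambda_\pm$, and
gives an occurrence of the flaw $\core(\pi)$ in $\out(\gamma)$. By Lemma
\ref{l:recognize}(1), no word of $\D_0$ occurs in $\out(\gamma)$. By Lemma
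\ref{l:recognize}(2), every occurrence of a flaw in $\out(\gamma)$ therefore
arises in this way. Finally, two subpaths share an edge if and only if their
cores overlap.
\end{proof}

\begin{lemma}\label{l:parse}
Let $w$ be a flawless positive word in $A\cup\{x,y,z\}$ of length at least $R$,
which is not a power of $z$. Then $w=w'\,\out(\pi)\,w''$ for some directed path
$\pi$, where $|w'|,|w''|\leq2K$. If $\pi$ is outside $\Lambda_\pm$, then
$\inp(\pi)$ is flawless.
\end{lemma}
\begin{proof}
Each subword of $w$ of length $R$ is either $z^R$ or a subword of the output of
a directed path. Subwords of these two kinds cannot overlap in $R-1$ letters,
so all are of the second kind. In particular a whole tile occurs in $w$ after
at most $2K$ letters.

Suppose the tile of an edge $e$ occurs in $w$, followed by at least $2K$ more
letters. Some subword of length $R$ contains the tile and these $2K$ letters,
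and lies in the output of a directed path. By Lemma \ref{l:recognize}(2), the
tile comes from an occurrence of $e$ in that path. So it is followed in $w$ by
the tile of an edge which starts where $e$ ends. Repeating this produces
$\pi$. A flaw in $\inp(\pi)$ would give a flaw in $w$.
\end{proof}

Put $\varphi=\eta_2-\lambda\eta_1$. Choose $\kappa\geq1$ so that
$|\varphi(u)|\leq\kappa\|u\|$ for all $u\in\Z^d$ and all $\lambda\in[0,1]$.

\begin{lemma}\label{l:bounded}
If $w$ is a flawless positive word in $x,y,z$ which is not a power of $z$, then
$\psi(w)\leq(2\kappa+1)R$.
\end{lemma}
\begin{proof}
For a play $\sigma$ of length $n$, define an additive function on positive
words in $A$ by
\[ \psi_\sigma(w)=K^n\,|w|\,\bigl(M(\sigma)-M\bigr)
+m^{-n}\varphi\bigl(N_\sigma v(w)\bigr). \]
The first term is non-positive, and $\|N_\sigma\|\leq(m/2)^n$. So
$\psi_\sigma(a)\leq\kappa2^{-n}$ for each $a\in A$, and $\psi_\sigma\leq0$ on
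tiles of weight $0$. If $\pi$ is a directed path in $\Lambda_i$ from $c$ to
$c'$, then \eqref{e:value} and \eqref{e:carry} give
\[ \psi_\sigma(\out(\pi))-\psi_{\sigma i}(\inp(\pi))
=m^{-n-1}\varphi\bigl(N_\sigma(c-c')\bigr)\leq\kappa2^{-n}. \]

We claim that $\psi_\sigma(w)\leq2R\kappa2^{-n}$ for all $\sigma$ and all
flawless positive words $w$ in $A$. We induct on $|w|$; the claim is clear if
$|w|<R$. Otherwise write $w=w'\,\out(\pi)\,w''$ as in Lemma \ref{l:parse}. The
words $w'$ and $w''$ contribute at most $4K\kappa2^{-n}$. The tiles of $\pi$ are
words in $A$, so $\pi$ lies in $\Lambda_\pm$ or in some $\Lambda_i$. In the first
case $\psi_\sigma(\out(\pi))\leq0$. In the second case $\inp(\pi)$ is flawless
and shorter than $w$, so
\[ \psi_\sigma(w)\leq4K\kappa2^{-n}+\kappa2^{-n}+2R\kappa2^{-n-1}
\leq2R\kappa2^{-n}. \]
This proves the claim.

Now let $w$ be as in the statement. If $|w|<R$ then $\psi(w)\leq R$. Otherwise
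Lemma \ref{l:parse} gives a path $\pi$, which must lie in $\Lambda_\base$. On the
tile with input $a$, the function $\psi$ takes the value
$\varphi(v(a))-M=\psi_\emptyset(a)$. Hence
$\psi(w)\leq4K+\psi_\emptyset(\inp(\pi))\leq R+2R\kappa$.
\end{proof}

Recall that $Q\colon F\to\mathbb{R}$ is a \emph{homogeneous quasimorphism} if it
is additive on cyclic subgroups and its \emph{defect}
$D(Q)=\sup|Q(gh)-Q(g)-Q(h)|$ is finite.

\begin{proposition}\label{p:qm}
There is a homogeneous quasimorphism $Q$ on $F$ such that
\begin{enumerate}
\item $Q(\inp(\gamma))=Q(\out(\gamma))$ for every closed path $\gamma$ in
$\Lambda$;
\item $Q(z)=1$; and
\item $Q(u)\geq\psi(u)$ for every positive word $u$ in $x,y,z$ and every
$\lambda\in[0,1]$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $ww'$ is reduced as written, then $\nu(ww')-\nu(w)-\nu(w')$ is $0$ or $1$. It
follows that $\nu(w)-\nu(w^{-1})$ has defect at most $3$. Its homogenization
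\[ q(w)=\lim_{j\to\infty}\frac{\nu(w^j)-\nu(w^{-j})}{j} \]
is a homogeneous quasimorphism. Define $\nu_z$ and $q_z$ in the same way,
counting disjoint occurrences of $z^R$ instead of flaws. Set
\[ C=(2\kappa+2)R,\qquad Q=Cq+Rq_z. \]
Lemma \ref{l:invariant} gives (1) for $q$, and $q_z$ vanishes on both sides of
(1). Since $q(z)=0$ and $q_z(z)=1/R$, we have (2).

For (3), find the flaw in $u$ which ends first, delete its last letter, and
repeat with the part of $u$ after that letter. The flaws found are disjoint.
So after deleting at most $\nu(u)$ letters we are left with at most $\nu(u)+1$
flawless words. A power $w$ of $z$ satisfies $\psi(w)\leq R+R\nu_z(w)$, and Lemma
\ref{l:bounded} covers the other flawless words. Therefore
\[ \psi(u)\leq C(\nu(u)+1)+R\nu_z(u). \]
Apply this to $u^j$, divide by $j$, and let $j\to\infty$. Both $\nu$ and $\nu_z$
vanish on $u^{-j}$, so the limit is (3).
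\end{proof}

\section{Cutting and splicing}\label{s:splice}

The quasimorphism $Q$ depends on neither $\lambda$ nor $L$. We now fix
$L\geq\max(K,3D(Q))$, which completes the definition of $G$.

Call a compact oriented surface $S_0$ mapped to $X$ \emph{positive} if it has no
closed components and each boundary component reads a nonempty positive word
in $x,y,z$. We write $\psi(\partial S_0)$ for the sum of $\psi$ over these words.

We use two standard facts about a compact oriented surface $S$ with no disk or
closed components.
\begin{itemize}
\item If $S$ maps to $Y$, then the sum of $Q$ over its boundary components is at
most $-\chi(S)D(Q)$. This is the easy half of Bavard duality
\cite[Section 2.6]{scl}.
\item If $S$ maps to $Y'$, with boundary components reading powers of $\omega$
whose exponents sum to $j$, then $-\chi(S)\geq3|j|$. Indeed, a nontrivial
commutator in a free group has $\scl$ equal to $1/2$ \cite{DH}, so
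$\scl(\omega)=3/2$ by the free product formula \cite[Theorem 2.93]{scl}.
\end{itemize}

\begin{lemma}\label{l:lower}
Every positive surface satisfies $-\chi(S_0)\geq\frac3L\,\psi(\partial S_0)$.
\end{lemma}
\begin{proof}
Make the map transverse to the middle levels of $\Lambda\times[0,1]$ and of the
annulus. Their preimage is a union of disjoint closed curves. A curve which
bounds a disk in $S_0$ is null-homotopic in its edge space, so it can be removed
by redefining the map near that disk. Remove all such curves and cut along the
others. This gives surfaces $S_1$ and $S_2$, mapping up to homotopy to $Y$ and
$Y'$, with $\chi(S_0)=\chi(S_1)+\chi(S_2)$. Neither has a disk component, since
the components of $\partial S_0$ are nontrivial in $\pi_1(X)$.

The components of $\partial S_2$ read powers of $\omega$, with total exponent
$j$, say. The boundary of $S_1$ consists of $\partial S_0$, some pairs
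$\inp(\gamma),\out(\gamma)^{-1}$, and some powers of $z$ with total exponent
$-Lj$. By Proposition \ref{p:qm} and the two facts above,
\[ \psi(\partial S_0)\leq-\chi(S_1)D(Q)+L|j|
\leq-\frac L3\bigl(\chi(S_1)+\chi(S_2)\bigr). \qedhere \]
\end{proof}

Given positive integers $\mathbf{n}=(n_x,n_y,n_z)$ with sum $n$, spell out
$x^{n_x}y^{n_y}z^{n_z}$ as $u_1\cdots u_n$, and define
\[ g(\mathbf{n})=u_1s\,u_2s\cdots u_ns\cdot r\,s^{-n}r^{-1}\in G. \]
The letters $r$ and $s$ allow a surface to rearrange the $u_j$ at will, at a
fixed price.

\begin{lemma}\label{l:splice}
\mbox{}
\begin{enumerate}
\item If $S$ is admissible for $g(\mathbf{n})$ with degree $j$, then there is a
positive surface $S_0$ with letter counts $j\mathbf{n}$ and
$-\chi(S)\geq j(n+1)-\chi(S_0)$.
\item If $S_0$ is positive with letter counts $j\mathbf{n}$, then there is an
admissible surface $S$ with $-\chi(S)/\deg S=n+1-\chi(S_0)/j$.
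\end{enumerate}
\end{lemma}
\begin{proof}
(1) Arrange that the boundary components spell powers of the word
$g(\mathbf{n})$, and that the map is transverse to the midpoints of the circles
$r$ and $s$. The preimage of these points consists of $j(n+1)$ arcs and some
closed curves. Compress the closed curves one at a time, discarding closed
components; this does not decrease $\chi$. Cutting along the arcs then gives a
surface $S_0$, mapping up to homotopy to $X$, with the stated Euler
characteristic and letter counts.

It remains to see that each component of $\partial S_0$ contains a letter. The
endpoints of the arcs divide $\partial S$ into segments. Each segment either
reads some $u_i$, or is trivial and lies between one of the pairs of letters
\[ (s,r),\quad (r,s^{-1}),\quad (s^{-1},s^{-1}),\quad (s^{-1},r^{-1}). \]
In $\partial S_0$, a segment which ends at a letter $t$ is followed by one which
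starts at $t^{-1}$. So $(s^{-1},r^{-1})$ is followed by $(r,s^{-1})$. A segment
ending at $s^{-1}$ is followed by some $u_i$ or by $(s,r)$, and $(s,r)$ is
followed by $u_1$. Thus every component contains a letter.

(2) Between each two consecutive letters of $\partial S_0$, insert two disjoint
intervals mapping to the basepoint. Call them the \emph{end} of the first letter
and the \emph{start} of the second. Divide the letters into $j$ lists, each
spelling $u_1\cdots u_n$. Within each list, attach a band from the end of each
letter to the start of the cyclically next one, respecting orientations, and
map the band around the circle $s$. Now $j$ boundary components read
$g_1=u_1s\cdots u_ns$. The rest run along the other sides of the bands and read
negative powers of $s$.

Free groups are residually $p$ for every prime $p$, so there is a finite cover,
of degree $j'$ say, in which all these powers of $s$ are multiples of $n$. Its
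boundary covers each of the loops $g_1$ and $s^{-n}$ with total degree $jj'$.
Join the $jj'$ lifts of the basepoint of $g_1$ to those of $s^{-n}$ by $jj'$
bands mapping around $r$. The result is admissible of degree $jj'$, and has
$-\chi=j'\bigl(jn-\chi(S_0)\bigr)+jj'$.
\end{proof}

\begin{proposition}\label{p:formula}
Let $\lambda\in[0,1]$ and $\tau\in\Q$. Suppose there are plays $\sigma$ with
$V_1(\sigma)=\tau$ and $M(\sigma)$ arbitrarily close to $M$. Let $E$ be a
positive integer with $E\tau\in\Z$, and let $\mathbf{n}=E\,(K/3+\tau,\,K/3,\,K)$.
Then
\[ \scl(g(\mathbf{n}))=\frac{n+1}2+\frac{3E}{2L}
\Bigl(\frac{2K}3-M-\lambda\tau\Bigr). \]
If one of these plays has $M(\sigma)=M$, then $g(\mathbf{n})$ has an extremal
surface.
\end{proposition}
\begin{proof}
We have $\psi(u_1\cdots u_n)=E(2K/3-M-\lambda\tau)$. So Lemmas \ref{l:splice}(1)
and \ref{l:lower} show that $\scl(g(\mathbf{n}))$ is at least the stated value.

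Now let $V_1(\sigma)=\tau$. The word $z^L$ bounds a surface of genus two in $X$,
with $\chi=-3$. For a suitable $j$, copies of the annulus in Lemma
\ref{l:tower} supply $jn_x$ letters $x$, $jn_y$ letters $y$ and
$jE(K/3+V_2(\sigma))$ letters $z$, and copies of the genus two surface supply the
remaining $jE(2K/3-V_2(\sigma))$ letters $z$. Together these form a positive
surface with letter counts $j\mathbf{n}$ and
\[ -\chi(S_0)=\frac{3jE}L\Bigl(\frac{2K}3-M(\sigma)-\lambda\tau\Bigr). \]
Lemma \ref{l:splice}(2) finishes the proof.
\end{proof}

\section{Examples}\label{s:examples}

Let $W_0,W_1,\ldots$ be the standard enumeration of the recursively enumerable
subsets of $\N$.

\begin{theorem}\label{t:main}
There is a torsion-free hyperbolic group $G$, given by a finite $C'(1/6)$
presentation, and an algorithm which takes $e\in\N$ and returns $g_e\in[G,G]$ and
$\rho_e\in\Q$ with the following properties.
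\begin{enumerate}
\item $\scl(g_e)\leq\rho_e$, with equality if and only if $W_e$ is empty.
\item If $W_e$ is finite, then $g_e$ has an extremal surface.
\item If $W_e$ is infinite, then $\scl(g_e)$ is a Liouville number, so $g_e$ has
no extremal surface.
\end{enumerate}
\end{theorem}
\begin{proof}
Every recursively enumerable relation on $\N$ is Diophantine \cite{Mat}. So there
is an integer polynomial $P$ such that, for $e,k\in\N$,
\[ |W_e|>k\quad\Longleftrightarrow\quad
P(e,k,\zeta)=0\mbox{ for some integer vector }\zeta. \]
Consider the following game. A position has coordinates
$(\bar e,\mu,k,h,t,j,\zeta)$. Initially $\mu=t=1$ and all other coordinates are
$0$. Every move increases the clock $t$ by one, and has one further effect.
\begin{itemize}
\item A \emph{load} increases $\bar e$ by one and doubles $\mu$. It pays
$(8\mu,6)$.
\item A \emph{search} changes $j$, or one coordinate of $\zeta$, by $\pm1$. It
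pays $(0,0)$.
\item A \emph{claim} increases $k$ by one and replaces $h$ by $t$. It pays
\[ \bigl(0,\ 1-2P(\bar e,k,\zeta)^2-2(j-kh)^2\bigr). \]
\end{itemize}
All right-hand sides refer to the position before the move. Let $G$ be the group
of this game. Lemma \ref{l:small} shows that it has the required form.

Fix $e$, and take $\lambda=2^{-e}$. The \emph{score} of a move is the second
coordinate of its payoff minus $\lambda$ times the first, so $M(\sigma)$ is the
discounted sum of the scores. The $i$th load scores $6-2^{i+2-e}$, which is at
least $2$ if $i\leq e$ and at most $-2$ if $i>e$. A search scores $0$, and a claim
scores an odd integer no greater than $1$. No move scores more than $6$. Since
$\theta<1/7$, the moves after time $t$ contribute less than $\theta^t$ in total.

Any finite play can be continued by searches. So by compactness there is an
infinite play $\sigma^*$ with $M(\sigma^*)=M$. We make three observations about it.

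First, no move of $\sigma^*$ has negative score. Such a move scores at most $-1$,
so replacing it and all later moves by searches would be an improvement.

Second, the first $e$ moves are loads. Otherwise let $t\leq e$ be the time of the
first move which is not a load. The moves from time $t$ on contribute less than
$2\theta^t$, while a load followed by searches would contribute at least
$2\theta^t$. By the first observation there are no further loads, so $\bar e=e$
from then on.

Third, $\sigma^*$ makes exactly $|W_e|$ claims. Every claim scores $1$, so a claim
made after $k$ earlier ones has $P(e,k,\zeta)=0$ and $j=kh$. Thus there are at most
$|W_e|$ claims. If there were only $k<|W_e|$ of them, then after the last load or
claim we could search until these two equations hold, and claim once more. This
would be an improvement.

Let $t_1<t_2<\cdots$ be the times of the claims. At time $t_{k+1}$ we have
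$j=kt_k$, and $j$ changes by at most one per move. Hence
\begin{equation}\label{e:gaps}
t_{k+1}>kt_k.
\end{equation}
Every prefix $\sigma$ of $\sigma^*$ of length at least $e$ has
\[ V_1(\sigma)=\tau_e:=\sum_{i=1}^e2^{i+2}\theta^i, \]
and $M(\sigma)$ tends to $M$ along these prefixes. Moreover
\[ M+\lambda\tau_e=V_2(\sigma^*)=\sum_{i=1}^e6\theta^i+\sum_k\theta^{t_k}. \]

Let $E$ be $\theta^{-e}$ times the order of the torsion subgroup of $H_1(G;\Z)$.
Define $\mathbf{n}$ as in Proposition \ref{p:formula}, with $\tau=\tau_e$, and put
\[ g_e=g(\mathbf{n}),\qquad
\rho_e=\frac{n+1}2+\frac{3E}{2L}\Bigl(\frac{2K}3-\sum_{i=1}^e6\theta^i\Bigr). \]
Both are computable from $e$. The element $g_e$ has an admissible surface, so its
homology class is torsion. By the choice of $E$, that class is a multiple of a
torsion class by the order of the torsion subgroup. So $g_e\in[G,G]$. Proposition
\ref{p:formula} gives
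\begin{equation}\label{e:final}
\scl(g_e)=\rho_e-\frac{3E}{2L}\sum_k\theta^{t_k},
\end{equation}
where the sum has $|W_e|$ terms. This proves (1).

If $W_e$ is finite, a finite prefix of $\sigma^*$ attains $M$, and Proposition
\ref{p:formula} gives (2). Suppose $W_e$ is infinite. The $k$th partial sum in
\eqref{e:final} is an integer divided by $B=\theta^{-t_k}$. By \eqref{e:gaps}, the
remainder is positive and less than $2B^{-k}$. So the sum is a Liouville number,
and hence so is $\scl(g_e)$. This proves (3).
\end{proof}

The set of $e$ with $W_e$ nonempty is not recursive. The set of $e$ with $W_e$
finite is $\Sigma_2$--complete, so neither it nor its complement is recursively
enumerable \cite[Chapter IV]{So}. This settles the first two parts of Question
\ref{q:main}.

\begin{corollary}\label{c:undec}
In the group $G$ of Theorem \ref{t:main}:
\begin{enumerate}
\item No algorithm decides, given $g\in[G,G]$ and $\rho\in\Q$, whether
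$\scl(g)<\rho$, or whether $\scl(g)=\rho$.
\item Neither the elements of $[G,G]$ which have an extremal surface, nor those
which do not, can be recursively enumerated. The same holds for the elements
whose $\scl$ is rational.
\end{enumerate}
\end{corollary}

The third part comes from looking at \eqref{e:final} when the sum has one term.

\begin{corollary}\label{c:denom}
There is no recursive function $f$ such that, whenever $g\in[G,G]$ has an extremal
surface, the denominator of $\scl(g)$ is at most $f(|g|)$.
\end{corollary}
\begin{proof}
Suppose there is such an $f$. Given a Turing machine, compute an index $e$ such
that $W_e=\{0\}$ if the machine halts and $W_e=\emptyset$ otherwise. If it halts,
then $g_e$ has an extremal surface, and
\[ \rho_e-\scl(g_e)=\frac{3E}{2L}\,\theta^{t_1} \]
is a positive rational number. Using $f$, we can compute an upper bound for its
denominator, and hence an upper bound $T$ for $t_1$. A claim at time $t_1$ requires
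a solution of $P(e,0,\zeta)=0$ with $\|\zeta\|\leq t_1$. So the machine halts if and
only if there is a solution with $\|\zeta\|\leq T$. This would solve the halting
problem.
\end{proof}

\begin{remark}
The undecidability is already visible in a fixed finite-dimensional space. Omit
the letter $r$ from the proof of Lemma \ref{l:splice}, and attach each band from the
end of a letter to its own start. This shows that the formal sum
\[ n_x(xs-s)+n_y(ys-s)+n_z(zs-s) \]
has stable commutator length $\scl(g(\mathbf{n}))-1/2$, in the sense of
\cite[Section 2.6]{scl}. These chains all lie in one space of dimension three. In a
free group, $\scl$ is piecewise rational linear on such a space \cite{rat}. In $G$,
no algorithm decides whether a rational point of the space lies in the open unit
ball.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Br} R.~Brooks, \emph{Some remarks on bounded cohomology}, Riemann surfaces
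and related topics, Ann. of Math. Stud. 97 (1981), 53--63.

\bibitem{hom} D.~Calegari, \emph{Surface subgroups from homology}, Geom. Topol. 12
(2008), 1995--2007.

\bibitem{scl} D.~Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan,
2009.

\bibitem{rat} D.~Calegari, \emph{Stable commutator length is rational in free groups},
J. Amer. Math. Soc. 22 (2009), 941--961.

\bibitem{sails} D.~Calegari, \emph{Scl, sails and surgery}, J. Topol. 4 (2011),
305--326.

\bibitem{CW} D.~Calegari and A.~Walker, \emph{Surface subgroups from linear
programming}, Duke Math. J. 164 (2015), 933--972.

\bibitem{Ch} L.~Chen, \emph{Scl in graphs of groups}, Invent. Math. 221 (2020),
329--396.

\bibitem{DT} J.-M.~Dumont and A.~Thomas, \emph{Syst\`emes de num\'eration et fonctions
fractales relatifs aux substitutions}, Theoret. Comput. Sci. 65 (1989), 153--169.

\bibitem{DH} A.~Duncan and J.~Howie, \emph{The genus problem for one-relator products
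of locally indicable groups}, Math. Z. 208 (1991), 225--237.

\bibitem{EF} D.~Epstein and K.~Fujiwara, \emph{The second bounded cohomology of
word-hyperbolic groups}, Topology 36 (1997), 1275--1289.

\bibitem{FL} F.~Fournier-Facio and Y.~Lodha, \emph{Algebraic irrational stable
commutator length in finitely presented groups}, arXiv:2110.06286.

\bibitem{GW} C.~Gordon and H.~Wilton, \emph{On surface subgroups of doubles of free
groups}, J. London Math. Soc. 82 (2010), 17--31.

\bibitem{He} N.~Heuer, \emph{The full spectrum of scl on recursively presented groups},
arXiv:1909.01309.

\bibitem{Ka} J.~Kari, \emph{A small aperiodic set of Wang tiles}, Discrete Math. 160
(1996), 259--264.

\bibitem{KN} E.~Khukhro and V.~Mazurov (eds.), \emph{Unsolved problems in group theory.
The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{LS} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

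\bibitem{Ma} J.~F.~Manning, \emph{Virtually geometric words and Whitehead's algorithm},
arXiv:0904.0724.

\bibitem{Mat} Yu.~Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{RS} E.~Rips and Z.~Sela, \emph{Canonical representatives and equations in
hyperbolic groups}, Invent. Math. 120 (1995), 489--512.

\bibitem{SS} A.~Salomaa and M.~Soittola, \emph{Automata-theoretic aspects of formal
power series}, Springer, 1978.

\bibitem{So} R.~Soare, \emph{Recursively enumerable sets and degrees}, Springer, 1987.

\bibitem{Zh} D.~Zhuang, \emph{Irrational stable commutator length in finitely presented
groups}, J. Mod. Dyn. 2 (2008), 499--507.

\end{thebibliography}

\end{document}
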